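\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CD}{\mathcal D}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Nonlinear instability of compressible boundary layers]{Nonlinear Tollmien--Schlichting instability of compressible boundary layers}
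\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tollmien--Schlichting waves are known to solve the linearized compressible Navier--Stokes equations around a subsonic boundary layer. We continue them into exact solutions of the nonlinear equations, for sectorially analytic profiles with positive wall shear, without concavity or monotonicity. In two dimensions and at every subsonic Mach number, these solutions leave the laminar flow at $t=-\infty$ and change its wall shear by a fraction independent of the viscosity. They converge to a solution of the nonlinear triple-deck system. In three dimensions and at every Mach number, they give an instability of order one in the velocity. The proof rests on a resolvent estimate in the maximum norm which is uniform in the Reynolds number, the Mach number and the frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
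Transition in a laminar boundary layer often begins with a Tollmien--Schlichting (T-S) wave, a slowly growing oscillation that owes its energy to viscosity. For incompressible flow such waves were constructed by Grenier--Guo--Nguyen \cite{GGN}. For compressible flow this was done by Yang--Zhang \cite{YZ} below Mach number $1/\sqrt3$, and then by Masmoudi--Wang--Wu--Zhang \cite{MWWZ} in the whole subsonic range.

These results concern the linearized equations. They do not tell whether the fluid actually departs from the laminar state, how far it goes, or which equations govern it once the wave has grown. The usual passage from linear to nonlinear instability gives little here, because the growth rate of a T-S wave is much smaller than the shear of the layer. The aim of this paper is to follow the wave, uniformly in the Reynolds number, up to the amplitude at which it becomes nonlinear.

\subsection{Problem and main results}
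Consider the barotropic Navier--Stokes equations in the half-space $y>0$, in dimension two or three:
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho\vec u)=0,\\
&\rho(\pa_t\vec u+\vec u\cdot\nabla\vec u)+M^{-2}\nabla\Pi(\rho)=\nu\Delta\vec u+b\nu\nabla(\nabla\cdot\vec u)+\rho\vec F,\\
&\vec u|_{y=0}=0.
\end{aligned}\right.
\end{equation}
Here $\nu>0$ is the viscosity, $b\ge0$ is fixed, and $M>0$ is the Mach number. The function $\Pi$ is real analytic near $1$, with $\Pi'(1)=1$. As in \cite{YZ}, we take $\vec F=-U''(y/\sqrt\nu)\vec e_1$, so that
\[
\rho=1,\qquad \vec u=\vec u_s:=U(y/\sqrt\nu)\vec e_1
\]
is a steady solution. No other force is used. The profile satisfies the following assumptions.
\begin{itemize}
\item $U(0)=0$, $U'(0)=1$, and $0<U(Y)\le1$ for $Y>0$.
\item $U$ is holomorphic near $0$ and in a sector $|\arg Y|<\theta_*$, in which $U-1$ decays exponentially.
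\end{itemize}
Examples are $1-e^{-Y}$, $\tanh Y$ and the normalized error function. The profile need not be monotone, concave, or stable for the Euler equations.

The first result concerns planar subsonic flow.

\begin{theorem}\label{thm1}
Let $M_0\in(0,1)$. There is $K_0\ge1$ such that for each $K_1>K_0$ there are $\ep_0,a_0,C>0$ with the following property. Let
\[
0<M\le M_0,\qquad K\in[K_0,K_1],\qquad \ep:=\nu^{1/8}\le\ep_0 .
\]
Then there are $\sigma\in[C^{-1},C]$, $\sigma'\in\mathbb R$, and a smooth solution $(\rho,\vec u)$ of the two-dimensional system \eqref{NS} on $-\infty<t\le0$, of period $2\pi\ep^3/K$ in $x$, such that with $a(t)=a_0e^{\sigma t/\ep^2}$,
\begin{gather}
\|(\rho-1,\vec u-\vec u_s)(t)\|_{H^j}\le C_j(\nu M)^{-C_j}a(t)\qquad\text{for all }j\ge0,\label{t1}\\
C^{-1}\nu^{1/8}a(t)\le\|(\vec u-\vec u_s)(t)\|_{L^\infty}\le C\nu^{1/8}a(t),\label{t2}\\
\Big|\sqrt\nu\,\pa_yu_1|_{y=0}-1-a(t)\cos\Big(\frac{Kx}{\ep^3}+\frac{\sigma't}{\ep^2}\Big)\Big|\le Ca(t)^2\le\frac{a(t)}2.\label{t3}
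\end{gather}
\end{theorem}

Here $u_1,u_2$ are the components of $\vec u$, and norms are taken over one period. The point is that $a_0$ does not depend on $\nu$. At this amplitude the nonlinear terms survive in the limit. Put $T=t/\ep^2$, $X=x/\ep^3$, $z=y/\ep^5$ and $\beta=\sqrt{1-M^2}$. The subsonic triple-deck system reads
\begin{equation}\label{TD}
\left\{\begin{aligned}
&\pa_T\mathcal U+\mathcal U\pa_X\mathcal U+\mathcal V\pa_z\mathcal U+\pa_XP=\pa_z^2\mathcal U,\qquad \pa_X\mathcal U+\pa_z\mathcal V=0,\\
&\mathcal U|_{z=0}=\mathcal V|_{z=0}=0,\qquad\lim_{z\to\infty}(\mathcal U-z)=A(T,X),\qquad P=\beta^{-1}|\pa_X|A.
\end{aligned}\right.
\end{equation}

\begin{theorem}\label{thm2}
Fix $M$ and $K$ in Theorem \ref{thm1}. As $\nu\to0$,
\[
\big(\ep^{-1}u_1,\ \ep^{-1}\pa_zu_1,\ \ep^{-3}u_2,\ (\ep M)^{-2}\pa_X\Pi(\rho)\big)\longrightarrow(\mathcal U,\pa_z\mathcal U,\mathcal V,\pa_XP)
\]
locally uniformly in $T\le0$, $X\in\mathbb R$, $z\ge0$. The limit solves \eqref{TD}, differs from the Couette flow $\mathcal U=z$, and tends to it as $T\to-\infty$.
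\end{theorem}

In three dimensions there is no restriction on $M$, and the instability reaches order one. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$.

\begin{theorem}\label{thm3}
Let $M>0$ be arbitrary. There are $k_*,c>0$ such that for each integer $k$ with $k_*\le k\le c\nu^{-3/8}$, the system \eqref{NS} has a smooth solution on $(-\infty,0]\times\mathbb T^2\times\mathbb R_+$ with
\[
\|(\rho-1,\vec u-\vec u_s)(t)\|_{H^j}\le C_j\nu^{-C_j}e^{ck^{2/3}t}\quad(j\ge0),\qquad\|(\vec u-\vec u_s)(0)\|_{L^\infty}\ge ck^{-1/3}.
\]
In particular, for any $j,N$ and small $\nu$, a perturbation of size at most $\nu^N$ in $H^j$ reaches the size $ck_*^{-1/3}$ in $L^\infty$ within a time $O(|\log\nu|)$.
\end{theorem}

\begin{remark}\label{rem}
We comment on the three theorems.
\begin{itemize}
\item[(a)] The leading term in Theorem \ref{thm1} is the T-S wave of \cite{YZ}, with frequency $K\nu^{-3/8}$. Its existence for the present class of profiles is part of the proof.
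\item[(b)] Fix $M$, $t_0>0$ and $\varsigma<2/3$. For small $\nu$, the perturbation at time $-t_0$ is at most $\exp(-ct_0\nu^{-1/4})$ in the norm $\|e^{|\pa_x|^\varsigma}\cdot\|_{H^j}$. By \eqref{t3}, the wall shear of the layer is therefore nonlinearly unstable, in arbitrarily short time, in every tangential Gevrey class of index larger than $3/2$.
\item[(c)] Theorem \ref{thm2} concerns the solutions issued from a T-S wave. It does not treat the general Cauchy problem for \eqref{TD}. We also do not decide whether planar perturbations grow beyond $\nu^{1/8}$, and we do not treat heat conduction.
\end{itemize}
\end{remark}

\subsection{Relevant literature}
For incompressible flow, Grenier \cite{G} derived nonlinear instability of boundary layers from an inviscid unstable mode. Grenier--Nguyen \cite{GN1} reached order one in $L^\infty$, allowing a very small force, by summing a series of correctors in analytic norms. For profiles that are stable for the Euler equations, instability up to a positive power of the viscosity is proved in \cite{GN2}, and Bian--Grenier \cite{BG} study the onset of nonlinear effects in T-S waves. The Gevrey index $3/2$ is matched by the stability theorem of G\'erard-Varet--Maekawa--Masmoudi \cite{GMM}. An inviscid instability caused by a spanwise base flow is found in \cite{LMWZ}. The flows considered here have no spanwise component.

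For compressible flow, the Prandtl expansion holds for analytic data \cite{WWZ}. Besides the T-S waves of \cite{YZ,MWWZ}, acoustic unstable modes of supersonic layers were constructed in \cite{Mack}, and long-wave modes of inviscid shear layers in \cite{WWWZ}. These instability results are linear. We know of no published nonlinear instability theorem for compressible T-S waves.

The triple deck was introduced by Stewartson, Neiland and Messiter, and Smith \cite{Sm} recognized that it describes T-S waves. Its well-posedness and ill-posedness are studied in \cite{IV,DG,GIM,DWWZ}. These works concern the reduced system itself, whereas Theorem \ref{thm2} obtains solutions of it from the compressible Navier--Stokes equations.

We use several known ideas. Summing all the correctors follows \cite{GN1}, here with Nagumo's weighted Cauchy estimates. The effective viscous flux is used as in Hoff \cite{H}, and one step of Lemma \ref{leminv} is Howard's semicircle argument \cite{Ho}. The reduction of oblique waves to planar ones goes back to Squire \cite{Sq} and Dunn--Lin \cite{DL}.

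\subsection{Strategy of proof}
In the variables $(t,x,y)/\sqrt\nu$ the viscosity is $\mu=\ep^4$. A T-S wave has wave number $\al\approx\ep$, eigenvalue $\la\approx\ep^2$, and nonlinear amplitude $\ep$. We sum the full expansion in powers of this wave.

\underline{Step 1. The dispersion relation.} The terms of order $n$ have $\Re\la\approx n\ep^2$ and $|\al|\lesssim n\ep$, and they all travel at the speed of the first one. We show that none of them with $n\ge2$ resonates with a mode of the linearized triple deck.

\underline{Step 2. The resolvent estimate.} At these frequencies we prove that the solution is bounded by $C|\la|^{-1}$ times the source in $L^\infty$, with no loss in $\ep$, $M$ or $n$. This is the main step. At low frequencies an exact change of unknowns turns the viscous system into the inviscid one, up to a term localized at the wall. The common speed of the harmonics is $O(\ep)$, which keeps them away from all inviscid eigenvalues. This is why no concavity is needed. At high frequencies the system reduces to scalar equations coupled through one number, the wall stress.

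\underline{Step 3. Summation.} With the pressure as an unknown, every derivative in the nonlinear terms is part of a material derivative. The transport of the density loses a normal derivative, which viscosity does not restore. We therefore prove Step 2 on complex rays, so that $Y\pa_Y$ is controlled by Cauchy's inequality. The nonlinearity then costs $n\ep^2$, which is exactly what the resolvent gains.

Sections 2, 3 and 4 carry out these steps in order. The Appendix contains the elementary estimates on ordinary differential equations.

\medskip
\noindent{\bf Notations.} We work on rays $Y=re^{i\theta}$, $r\ge0$, $|\theta|\le\theta_0$. A prime denotes $d/dY$, or $d/dz$ for functions of $z$, and $\|\cdot\|$ is the supremum on the ray. Fractional powers are principal. Constants in $\lesssim$, $\approx$ and $O(\cdot)$ never depend on $\ep$, $M\in(0,M_0]$, $\theta$, or the frequency. We fix $\delta>0$ with $|U-1|+|U'|+|U''|\lesssim e^{-\delta r}$, and put $b_1=1+b$.

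\section{Growing mode of the triple deck}
For $k>0$ and $\Re\ell>0$, the linearization of \eqref{TD} at $\mathcal U=z$ leads to
\begin{equation}\label{LTD}
\begin{gathered}
(\ell+ikz)u+V+ikP-u''=F,\qquad V'=-iku,\qquad u(0)=V(0)=0,\\
P=\beta^{-1}kA,\qquad A=\lim_{z\to\infty}z^{-1}\int_0^zu .
\end{gathered}
\end{equation}
We consider solutions with $u$ bounded on a ray $|\arg z|<\pi/12$. Set
\[
z_0=(ik)^{-2/3}\ell,\qquad\CD(k,\ell)=\Ai'(z_0)-(ik)^{1/3}\frac k\beta\int_{z_0}^\infty\Ai .
\]
Since $\arg z_0\in(-5\pi/6,\pi/6)$ and the zeros of $\Ai$ are negative, $\Ai(z_0)\ne0$. Negative $k$ are always reduced to positive $k$ by complex conjugation.

\begin{lemma}\label{lemTD}
For $F=0$, the problem \eqref{LTD} has a nonzero solution if and only if $\CD(k,\ell)=0$. It is then unique up to a factor, and $u'(0)\neq0$. Moreover, if $\CD(k,\ell)=0$, there is $F\in C_c^\infty([0,\infty))$ for which \eqref{LTD} has no solution on the real ray.
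\end{lemma}
\begin{proof}
If $F=0$, then $\omega=u'$ solves $\omega''=(\ell+ikz)\omega$. Hence $\omega$ is a multiple of $\Ai(z_0+(ik)^{1/3}z)$. Also $\omega'(0)=ikP$ and $A=\int_0^\infty\omega$. For $\omega\neq0$, the pressure law is therefore equivalent to $\CD=0$.

Now let $\CD=0$. Choose a smooth $u_*$ with $u_*(0)=0$, $u_*=1$ for $z\ge1$, and $\int_0^\infty(u_*-1)=\ell/(ik)$. Then $F=(\ell+ikz)u_*-ik\int_0^zu_*-u_*''$ vanishes for $z\ge1$. If $u$ solved \eqref{LTD}, the preceding computation applied to $u-u_*$ would give $P=\beta^{-1}k(A-1)$, a contradiction.
\end{proof}

\begin{lemma}\label{lemroot}
There is $K_0$ such that for $K\ge K_0$ and $M\in[0,M_0]$, the function $\CD(K,\cdot)$ has a simple zero
\[
\ell_0=-iK^2/\beta+\sqrt\beta\,e^{-i\pi/4}+O(K^{-2}),
\]
continuous in $(K,M)$. Moreover,
\begin{equation}\label{nonres}
\CD(jK,\ n\Re\ell_0+ij\Im\ell_0)\ne0\qquad(n\ge2,\ 1\le j\le n).
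\end{equation}
\end{lemma}
\begin{proof}
For large $|z_0|$ with $|\arg z_0|\le5\pi/6$, the Airy expansions \cite{O} give
\[
\Ai'(z_0)\Big/\int_{z_0}^\infty\Ai=-z_0-z_0^{-1/2}+O(|z_0|^{-2}).
\]
Thus, for $k\ge K$, $\Re\ell>0$ and $|\ell|\ge Kk/2$, the equation $\CD=0$ is equivalent to
\[
\ell+ik^2/\beta+ik\ell^{-1/2}\big(1+O(k|\ell|^{-3/2})\big)=0 .
\]
Here $k|\ell|^{-1/2}\ll|\ell|$. So a root satisfies first $|\ell|\approx k^2$, then $\ell=-ik^2/\beta+O(1)$, and finally
\[
\ell=-ik^2/\beta+\sqrt\beta e^{-i\pi/4}+O(k^{-2}).
\]
For $k=K$, Rouch\'e's theorem gives exactly one root in the disk of radius $\sqrt\beta/2$ around $-iK^2/\beta+\sqrt\beta e^{-i\pi/4}$. All the roots just described have real part $\sqrt{\beta/2}+O(K^{-2})$. The points in \eqref{nonres} satisfy $|\ell|\ge Kk/2$ and have real part at least $2\Re\ell_0$, so they are not roots.
\end{proof}

\section{Solvability of the resolvent problem}
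Let $\mu=\ep^4$, $s=\la+i\al U$, $\Delta_\al=\pa_Y^2-\al^2$ and $d=i\al u+v'$. We study the following problem for $\Xi=(u,v,q)$, where $q/M$ is the pressure perturbation:
\begin{equation}\label{res}
\left\{\begin{aligned}
&su+U'v+i\al q/M+\mu MU''q-\mu\Delta_\al u-i\al b\mu d=f_1,\\
&sv+q'/M-\mu\Delta_\al v-b\mu d'=f_2,\\
&sq+d/M=g,\qquad u(0)=v(0)=0 .
\end{aligned}\right.
\end{equation}
The frequencies satisfy, for a fixed $c_1\ge1$,
\begin{equation}\label{Sigma}
|\Im\la|\le c_1\ep|\al|,\qquad\Re\la\ge c_1^{-1}(\ep|\al|+\ep^2),\qquad\al=0\ \text{ or }\ |\al|\ge\ep .
\end{equation}
We may assume $\al\ge0$, and we write $\al=\ep k$, $\la=\ep^2\ell$.

Introduce the effective viscous flux $p=q/M-b_1\mu d$, the scaled vorticity $\tau=\mu(u'-i\al v)$, and $\Gamma=1+b_1\mu M^2s$. Then \eqref{res} becomes
\begin{equation}\label{first}
\begin{aligned}
u'&=i\al v+\tau/\mu,&\tau'&=su+U'v+i\al p+\mu MU''q-f_1,\\
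v'&=d-i\al u,&p'&=f_2-sv-i\al\tau,\\
d&=M(g-Msp)/\Gamma,\qquad&q&=M(p+b_1\mu Mg)/\Gamma .
\end{aligned}
\end{equation}
A solution is called bounded if $(u,v,p,\tau)$ is. Define
\[
m^2=\al^2+s/\mu,\qquad\vt=\mu M^2s/\Gamma,\qquad\ka^2=\al^2+\vt s/\mu .
\]
By Lemma \ref{lemsym}, for small $\theta_0$ we have $|s|\approx|\la|+\al\min(r,1)$ and
\begin{equation}\label{sym}
\begin{gathered}
\Re(e^{i\theta}m)\approx|m|\approx\al+\sqrt{|s|/\mu},\qquad\Re(e^{i\theta}\ka)\approx|\ka|,\\
|\vt|\lesssim1,\qquad\al+|\vt m|\lesssim|\ka|\lesssim|m|,\qquad M|s|\lesssim|\ka\Gamma| .
\end{gathered}
\end{equation}
The norms of the solution and of the source are
\[
\CE=\|\Xi\|+\|u'/m\|+\|\al p/(\mu m^2)\|,\qquad\CF=\|(f_1,f_2,g)\| .
\]
Note that $|\tau|\lesssim\mu|m|\CE$. The main result of this section is the following.

\begin{proposition}\label{propres}
There are $\theta_0,N>0$ such that for each $d_0>0$ the following holds for small $\ep$, for all $M\in(0,M_0]$ and $(\al,\la)$ satisfying \eqref{Sigma}, and on every ray $|\theta|\le\theta_0$.

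(1) Every bounded solution of \eqref{res} satisfies $\CE\lesssim\CF/|\la|+\ep|u'(0)|$.

(2) Call $(\al,\la)$ regular if $\al=0$, or $|\ell|\ge N$, or $|\CD(k,\ell)|\ge d_0$. In this case \eqref{res} has a unique bounded solution for each bounded continuous source, and
\begin{equation}\label{main}
\CE\lesssim\CF/|\la| .
\end{equation}
\end{proposition}

As $r\to\infty$, the matrix of \eqref{first} tends to a matrix with eigenvalues $\pm m(\infty)$, $\pm\ka(\infty)$. By Lemma \ref{lemode}, the decaying homogeneous solutions form a plane. There are two boundary conditions, so uniqueness implies existence. Only the a priori estimates have to be proved.

\subsection{High frequencies}
\begin{lemma}\label{lemhigh}
There are $C_0,C_1$ such that \eqref{main} holds if $|\la|\ge C_0$ or $|\la|\ge C_1\al$.
\end{lemma}
\begin{proof}
In the first case put $s_*=s$ and $\eta_0=1/C_0$. In the second put $s_*=\la$ and $\eta_0=0$. In this proof $m,\ka,\vt,\Gamma$ are computed from $s_*$, which does not change their orders of magnitude. Since $|s_*'/s_*|\lesssim\eta_0\al$,
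\[
|m'|\lesssim\eta_0|m|^2,\qquad|\ka'|\lesssim\eta_0|\ka|^2,\qquad|\vt'|\lesssim\eta_0\al .
\]
We move the remaining terms to the sources:
\[
f_1^*=f_1-U'v-\mu MU''q-(s-s_*)u,\quad f_2^*=f_2-(s-s_*)v,\quad g^*=g-(s-s_*)q .
\]
With $G=Mg^*/\Gamma$ we have $d=G-\vt p/\mu$, and \eqref{first} gives
\begin{align}
(p'-f_2^*)'-\ka^2p&=i\al f_1^*-s_*'v-s_*G,\qquad(p'-f_2^*)(0)=-i\al\tau_0,\label{hp}\\
\mu(m^2u-u'')&=H:=f_1^*-i\al\mu G-i\al(1-\vt)p,\label{hu}\\
(v'-d)'-m^2v&=(p'-f_2^*)/\mu,\label{hv}
\end{align}
where $\tau_0=\tau(0)=\mu u'(0)$. Set
\[
\CP=\|\ka p\|+\|p'-f_2^*\|,\qquad\CF_1=\|\al f_1^*/\ka\|+\|f_2^*\|+\|g^*\|+\|s_*'v/\ka\| .
\]
Lemma \ref{lemscal} and its proof, applied to \eqref{hp}, yield
\begin{equation}\label{hp2}
\CP\lesssim\CF_1+\al|\tau_0|,\qquad\ka p=i\al\tau_0e^{-\int_0^Y\ka}+O(\CF_1+\eta_0\CP).
\end{equation}

\emph{The wall stress.} Applied to \eqref{hu}, the same lemma gives
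\[
\tau_0=\int_0^\infty e^{-\int_0^Ym}(H-\mu m'u)\,dY,\qquad\al\|\mu mu\|\lesssim\al\|H/m\|\lesssim\CF_1+\CP+\mu\al\|G\| .
\]
We insert \eqref{hp2} in $H$. One integration by parts shows that
\[
\al^2\int_0^\infty e^{-\int_0^Y(m+\ka)}\frac{1-\vt}{\ka}\,dY=\frac{\al^2(1-\vt)}{\ka(m+\ka)}\Big|_{Y=0}+O(\eta_0).
\]
Since $\al|\tau_0|\le\CP$, we obtain
\[
|L|\,\al|\tau_0|\lesssim\CF_1+\mu\al\|G\|+\eta_0\CP,\qquad L=1-\frac{\al^2(1-\vt)}{\ka(m+\ka)}\Big|_{Y=0}.
\]
The identity $\ka^2-\al^2=\vt(m^2-\al^2)$ gives
\[
L=\frac m{m+\al}\Big(1+\frac{\vt\al(m+\al)}{\ka(\ka+\al)}\Big)\Big|_{Y=0}.
\]
At $Y=0$ we have $s_*=\la$. Suppose $\phi=\arg\la\ge0$, the other sign being symmetric. Then $\vt$, $\ka$ and $\ka+\al$ have arguments in $[0,\phi]$, and $m+\al$ has argument in $[0,\phi/2]$. The last fraction thus has argument in $[-2\phi,3\phi/2]$. By \eqref{Sigma}, $\phi$ stays away from $\pi/2$, so $|L|\gtrsim1$. For small $\eta_0$ we conclude that
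\begin{equation}\label{hP}
\CP\lesssim\CF_1+\mu\al\|G\| .
\end{equation}

\emph{The fluid variables.} Let $\Lambda=|\la|+\mu\al^2\lesssim\mu|m|^2$. From $|\Gamma|\gtrsim1+\mu M^2|\la|$ we get
\[
\mu\al\|G\|/\Lambda+\|G/m\|+\mu M\|G\|\lesssim\|g^*\|/|\la| .
\]
Apply Lemma \ref{lemscal} to \eqref{hu} and \eqref{hv}. By \eqref{sym}, $|\vt p/(\mu m)|\lesssim\CP/\Lambda$ and
\[
|q|\lesssim\frac{M\CP}{|\ka\Gamma|}+\mu M|G|\lesssim\frac{\CF_1}{|\la|}+\mu M\|G\| .
\]
Together with \eqref{hP}, these bounds give
\begin{equation}\label{hE}
|\la|\CE\lesssim\|(f_1^*,f_2^*,g^*)\|+\|s_*'v/\ka\| .
\end{equation}
In the first case the right side is $O(\CF+\CE)$, and we take $C_0$ large.

In the second case, $|\vt|/(\mu|\ka|)=|\ka^2-\al^2|/|\la\ka|\lesssim\min(1,|\ka/\la|)$. So \eqref{hP} implies
\[
\|d\|\lesssim\frac\al{|\la|}\|f_1^*\|+\|f_2^*\|+\|g^*\| .
\]
Moreover $\|U'v\|\lesssim\|v'\|\le\|d\|+\al\CE$, because $v(0)=0$. For large $C_1$ it follows that $\|v'\|\lesssim\CF+(\al+\mu)\CE$. Then \eqref{hE} gives $|\la|\CE\lesssim\CF+(\al+\mu)\CE$. As $\mu\lesssim\ep^2|\la|$, the proof is complete.
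\end{proof}

\subsection{The inviscid system}
We now fix $C_0,C_1$. In this subsection and the next we assume $|\la|\le C_0$ and $|\la|\le C_1\al$. Put
\[
c=i\la/\al,\qquad W=U-c,\qquad B=1-M^2W^2,
\]
so that $s=i\al W$. By \eqref{Sigma} and Lemma \ref{lemsym},
\begin{equation}\label{low}
\begin{gathered}
|c|\lesssim1,\qquad\Im c\gtrsim|c|,\qquad\Re c=O(\ep),\qquad\mu\al^2\lesssim\ep^2|\la|,\\
|W|\approx|c|+\min(r,1),\qquad\Re(e^{i\theta}B^{1/2})\approx|B|\approx1 .
\end{gathered}
\end{equation}
Consider the inviscid equations for a displacement $\varphi$ and a pressure $p$:
\begin{equation}\label{inv}
\varphi'=(W^{-2}-M^2)p+\frac{ih}{\al W^2},\qquad p'=\al^2W^2\varphi+f .
\end{equation}

\begin{lemma}\label{leminv}
For small $\ep$, every bounded solution of \eqref{inv} satisfies
\[
\CZ:=\Big\|\frac\varphi{1+r}\Big\|+\al\|W\varphi\|+\Big\|\frac pW\Big\|\lesssim\CG:=\frac{\|h\|+\|f\|}{|\la|}+|\varphi(0)| .
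\]
\end{lemma}
\begin{proof}
\emph{Step 1. Small $\al$.} Let $W_\infty=1-c$ and $B_\infty=1-M^2W_\infty^2$. The function $E=W^{-2}-W_\infty^{-2}$ satisfies $|E|\lesssim e^{-\delta r}|W|^{-2}$. Define
\[
J(Y)=\int_Y^\infty E\,(p+ih/\al),\qquad\chi=\varphi+J,\qquad S=\|p\|+\al\|\chi\| .
\]
Since $|\la|=\al|c|$,
\begin{equation}\label{J}
|WJ|\lesssim e^{-\delta r/2}(S+|c|\CG),\qquad\chi'=W_\infty^{-2}(B_\infty p+ih/\al).
\end{equation}
Also $p'=\al^2W_\infty^2\chi+f+e$, where
\[
e=\al^2(W^2-W_\infty^2)\chi-\al^2W^2J,\qquad|e|\lesssim\al e^{-\delta r/2}(S+|c|\CG).
\]
With $\zeta=\al W_\infty^2B_\infty^{-1/2}$, the functions $p_\pm=p\pm\zeta\chi$ solve
\begin{equation}\label{ppm}
p_\pm'=\pm\al B_\infty^{1/2}p_\pm+f+e\pm iB_\infty^{-1/2}h .
\end{equation}
Set $S_1=|c|\CG+\al S$. Integrating $p_+$ from infinity and $p_-$ from zero gives
\[
\|p_+\|\lesssim S_1,\qquad S\lesssim|p(0)|+S_1 .
\]
Since $\|p'\|\lesssim S_1$, we have $\chi(0)=Ip(0)+O(S_1/|c|)$, where $I=\int_0^\infty E=O(1/|c|)$. Hence
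\[
|1+\zeta I|\,|p(0)|\lesssim(1+\al/|c|)S_1 .
\]
As $c\to0$, comparison of $W$ with $Y-c$ gives $I=-1/c+O(|\log|c||)$, while $\zeta=\al\beta^{-1}(1+O(|c|))$. Because $\Im c\gtrsim|c|$, it follows that $|1+\zeta I|\gtrsim1+\al/|c|$ for $|c|\le c_*$, with $c_*$ small. For $|c|\ge c_*$ the same bound holds when $\al$ is small. Thus $|p(0)|\lesssim S_1$, and there is $\al_*>0$ such that
\begin{equation}\label{S}
\|p\|+\al\|\chi\|\lesssim|c|\CG,\qquad|\chi(0)|\lesssim\CG\qquad(\al\le\al_*).
\end{equation}
Together with \eqref{J}, this proves the lemma for $\al\le\al_*$.

\emph{Step 2. Large $\al$.} For $\al\ge\al_*$ put $\psi=W\varphi$ and $\varpi=(p+U'\psi/B)/W$. Then
\begin{equation}\label{ray}
\psi'=B\varpi+\frac{ih}{\al W},\qquad\varpi'=\al^2\psi+\frac{(U'/B)'}W\psi+\frac fW+\frac{ihU'}{\al W^2B}.
\end{equation}
Now let $S=\|\varpi\|+\al\|\psi\|$. From $\|\psi'\|\lesssim S+\CG$ and $\psi(0)=-c\varphi(0)$ we get
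\[
|\psi/W|\lesssim(1+r)(S+\CG),\qquad\CZ\lesssim S+\CG .
\]
The variables $\varpi\pm\al B^{-1/2}\psi$ diagonalize the main part of \eqref{ray}, with exponents $\pm\al B^{1/2}$. The last source in \eqref{ray} is $O(\CG)$ in $L^1$. The other sources in the diagonal system are $O(\al\CG)$ in $L^\infty$, and $\al|\psi(0)|\le C_0\CG$. Integrating as in Step 1, we obtain for some $c'>0$
\begin{equation}\label{cpt}
S\lesssim\CG+\sup_{r_1\ge0}\int_0^\infty e^{-c'\al|r-r_1|}e^{-\delta r}\big(|\psi/W|+\al|\psi|\big)\,dr .
\end{equation}
The integral is $O((S+\CG)/\al)$. This proves the lemma for $\al\ge\al^*$, with $\al^*$ large.

\emph{Step 3. Intermediate $\al$.} Suppose that the estimate fails for $\al\in[\al_*,\al^*]$. Then there is a sequence with $\ep\to0$, $S=1$ and $\CG\to0$, along which $\al,c,M,\theta$ converge. By \eqref{low}, the limit of $c$ is $ic_i$ with $c_i\ge0$. By \eqref{ray}, a subsequence of $(\psi,\varpi)$ converges locally uniformly to a bounded solution of the homogeneous system with $\psi(0)=0$. By \eqref{cpt} and dominated convergence, $\psi\not\equiv0$.

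This solution is holomorphic at $0$. Indeed, if $c_i=0$, the origin is a regular singular point with exponents $0$ and $1$, and $\psi(0)=0$ selects the second one. By Lemma \ref{lemode}, the solution also decays on the real ray. There $p\bar\varphi$ vanishes at both ends, so \eqref{inv} gives
\[
\int_0^\infty\Big(\frac{|\varphi'|^2}{W^{-2}-M^2}+\al^2W^2|\varphi|^2\Big)dY=0 .
\]
If $c_i=0$, both coefficients are positive. If $c_i>0$, both have negative imaginary part, because $U>0$. In either case $\varphi=0$, a contradiction.
\end{proof}

\subsection{Viscous coupling and the lower deck}
Let $\Xi$ be a bounded solution of \eqref{res}, and define
\begin{equation}\label{phi}
\varphi=\frac1s\Big(v+\frac{i\al\tau}s\Big).
\end{equation}
Eliminate $u$ from the equation for $v'$ in \eqref{first} by means of the equation for $\tau'$. One finds that $(\varphi,p)$ solves \eqref{inv} exactly, with
\begin{equation}\label{h}
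f=f_2,\qquad h=f_1-\mu MU''q+2\tau s'/s-W\big(Mg-(\Gamma-1)d\big).
\end{equation}
Put $\mathcal R=\|\tau s'/s\|/|\la|$. As $s'(0)=i\al$, we have $|\varphi(0)|\le\mathcal R$. Using $|d|\le\CF+|s|\CE$ and \eqref{low}, we get from Lemma \ref{leminv}
\[
\CZ\lesssim\CG\lesssim\CF/|\la|+\ep^2\CE+\mathcal R .
\]
By \eqref{phi} and \eqref{first},
\[
|v|\lesssim\CZ+\ep\CE,\qquad|U'v/s|\lesssim\CZ+\mathcal R,\qquad|q|+|\al p/s|\lesssim\CZ+\CF/|\la| .
\]
Finally, Lemma \ref{lemairy} applies to
\[
(s-\mu\Delta_\al)u=f_1-U'v-\mu MU''q-i\al(p+\mu d).
\]
Collecting these bounds and absorbing the terms $O(\ep\CE)$, we arrive at
\begin{equation}\label{key}
\CE\lesssim\frac\CF{|\la|}+\mathcal R,\qquad\frac{|\tau s'/s|}{|\la|}\lesssim\frac{\ep\, e^{-\delta r}}{|s|^{1/2}}\,\CE .
\end{equation}
The second inequality uses $|\tau|\lesssim\sqrt{\mu|s|}\,\CE$ and $\al\lesssim|\la|/\ep$. When $\ell$ is bounded, $\mathcal R$ cannot be absorbed, and the triple deck appears.

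\begin{lemma}\label{lemlim}
Consider a sequence of bounded solutions with $\ep\to0$, $\CE\lesssim1$ and $\CF\lesssim\ep^2$, along which $k\ge1$, $\ell$, $M$ and $\theta$ converge. Then $\|v\|+\|q\|\lesssim\ep$. Suppose in addition that $\ep^{-2}f_1(\ep z)\to F(z)$ locally uniformly, and that
\begin{equation}\label{far}
\lim_{R\to\infty}\limsup_{\ep\to0}\ \ep^{-2}\sup_{r\ge R}|(f_1,f_2,g)|=0 .
\end{equation}
Then a subsequence of $(u,\ep^{-3}\tau,\ep^{-2}v,\ep^{-1}p)(\ep z)$ converges locally uniformly to $(u,u',V,P)$, where $(u,V,P)$ solves \eqref{LTD}.
\end{lemma}
\begin{proof}
Here $\al\approx|c|\approx\ep$ and $\CG\lesssim1$. The first claim follows from \eqref{J}, \eqref{S} and \eqref{phi}, and it implies $d=O(\ep^2)$. The four rescaled functions and, by \eqref{first}, their $z$-derivatives are locally bounded. We pass to the limit in \eqref{first} and obtain the first line of \eqref{LTD}, with $P$ constant and $|u'|\lesssim(1+|z|)^{1/2}$.

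It remains to prove the pressure law. By \eqref{ppm}, \eqref{h}, \eqref{key} and \eqref{far},
\[
|p(0)+\zeta\chi(0)|\lesssim\int_0^\infty e^{-c'\ep r}(|f_2|+|h|+|e|)\,dr=o(\ep).
\]
Along a subsequence, $\chi(0)$ has a limit $-A$, and so $P=\beta^{-1}kA$. On the other hand, \eqref{J} and \eqref{S} give
\[
|\varphi(\ep z)-\chi(0)|\lesssim(1+|z|)^{-1}+\ep^2|z| .
\]
By \eqref{phi}, $\varphi(\ep z)$ converges to $V/(\ell+ikz)+iku'/(\ell+ikz)^2$. Letting $z\to\infty$, we find $V/(ikz)\to-A$. This means $z^{-1}\int_0^zu\to A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propres}]
By Lemma \ref{lemhigh} we may assume $|\la|\le\min(C_0,C_1\al)$. If $|\ell|\ge N$ with $N$ large, \eqref{key} gives \eqref{main}.

If $|\ell|\le N$, then $1\le k\lesssim1$, and $|s|\gtrsim\ep^2R$ for $r\ge\ep R$. For a large fixed $R$, \eqref{key} therefore gives
\begin{equation}\label{loc}
\CE\lesssim\CF/|\la|+\ep^{-3}\sup_{r\le\ep R}|\tau| .
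\end{equation}
If one of the claimed estimates failed, there would be a sequence with $\ep\to0$, $\CE=1$ and $\CF=o(\ep^2)$. By Lemma \ref{lemlim} and \eqref{loc}, it would produce a nonzero solution of \eqref{LTD} with $F=0$. In case (1) this solution has $u'(0)=0$, and in case (2) we have $\CD\ne0$. Both contradict Lemma \ref{lemTD}.
\end{proof}

\subsection{Holomorphic solutions}
For $n\ge1$ and $\theta\in[\theta_0/2,\theta_0]$, define
\[
\Omega_{n,\theta}=\{|\arg Y|<\theta\}\cup\{|Y|<(M\ep/n)^{10}e^\theta\},\qquad\|f\|_{n,\theta}=\sup_{\Omega_{n,\theta}}|(1+M\ep^2Y)f| .
\]
The disk will give smoothness up to the wall, and the weight will give finite energy.

\begin{corollary}\label{corhol}
Let $(\al,\la)$ be regular, with $|\la|\approx n\ep^2$. If the source is holomorphic in $\Omega_{n,\theta}$ and has finite norm, then so is the solution, and
\begin{equation}\label{hol}
\|\Xi\|_{n,\theta}+\frac1{n\ep}\sup_{\Omega_{n,\theta}}|v'|\lesssim\CE_*:=\frac{\|(f_1,f_2,g)\|_{n,\theta}}{n\ep^2}.
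\end{equation}
Without regularity, a bounded homogeneous solution on the real ray extends holomorphically and satisfies \eqref{hol} with $\CE_*=\ep|u'(0)|$.
\end{corollary}
\begin{proof}
By Lemma \ref{lemode}, the solutions on the different rays form one holomorphic function, which is $O(1/r)$ on each ray. On each ray $\CE\lesssim\CE_*$. Since $d=M(g-sq)$, we also have $|d|+|v'|\lesssim n\ep\CE_*$.

The function $(1+M\ep^2Y)\Xi$ solves \eqref{res} with the weighted source plus a commutator. The commutator is bounded by
\[
C\ep^2\big(|v|+|q|+\mu|u'|+\mu\al|v|+\mu|v'|+\mu|d|\big)\lesssim|\la|\CE_* .
\]
A second application of Proposition \ref{propres} proves \eqref{hol} in the sector.

On the disk, the coefficients of \eqref{first} are $O(n\ep^{-4})$. The source and $(u,v,p,\tau)(0)$ are $O(n\CE_*/M)$. By Gronwall's inequality, $(u,v,p,\tau)$ varies by $O(\CE_*)$ on the disk. There $|\Gamma|\approx1+\mu M^2|\la|$, so the formula for $q$ in \eqref{first} gives $|q|\lesssim|q(0)|+\CE_*$. The bound for $v'$ follows as before.
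\end{proof}

\section{Proofs of the theorems}
We now use the variables $(t,x,y)/\sqrt\nu$, which we call $(t,x,Y)$. Write the velocity as $(U+u,v)$ and put $\Pi(\rho)-\Pi(1)=Mq$. Thus $\rho=R(Mq)$, where $R$ is analytic and $R(0)=R'(0)=1$. Let
\[
D_0=\pa_t+U\pa_x,\qquad D_1=u\pa_x+v\pa_Y .
\]
Then \eqref{NS} becomes $\mathcal L\Xi=\CN(\Xi)$. The operator $\mathcal L$ acts on $e^{\la t+i\al x}\Xi(Y)$ by the left side of \eqref{res}, and
\begin{equation}\label{N}
\CN(\Xi)=-\begin{pmatrix}(R-1)(D_0u+U'v)+RD_1u+\mu U''(R-1-Mq)\\(R-1)D_0v+RD_1v\\(R'/R-1)D_0q+(R'/R)D_1q\end{pmatrix}.
\end{equation}
Up to powers of $M\le1$, each term is a fixed analytic function of $Mq$ times one of
\begin{equation}\label{quad}
qD_0\Xi,\qquad qU'v,\qquad u\pa_x\Xi,\qquad(v/Y)\,Y\pa_Y\Xi,\qquad\mu U''q^2 .
\end{equation}
We take $K_0$ from Lemma \ref{lemroot}. Then we choose $c_1$ so large that all the frequencies below satisfy \eqref{Sigma} for $K\in[K_0,K_1]$.

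\subsection{The linear wave}
\begin{lemma}\label{lemeig}
For small $\ep$ there is $\ell_\ep$ such that the homogeneous problem \eqref{res} with $\al=\ep K$ and $\la=\ep^2\ell_\ep$ has a bounded solution $\Xi_*$ with $\ep u_*'(0)=1$. Moreover $\ell_\ep-\ell_0\to0$ as $\ep\to0$, uniformly in $M$ and $K$.
\end{lemma}
\begin{proof}
Suppose that there is a sequence with $\ep\to0$, along which $M$ and $K$ converge, and a small closed disk around the limit of $\ell_0$ which contains no eigenvalue. Take $F$ from Lemma \ref{lemTD}. Solve \eqref{res} on the real ray with source $(\ep^2F(Y/\ep),0,0)$.

The number $\ep u'(0)$ is holomorphic in $\ell$ on the disk. It is uniformly bounded on the boundary circle by Proposition \ref{propres}(2), and hence at the center. By Proposition \ref{propres}(1), $\CE\lesssim1$ at the center. Lemma \ref{lemlim} now produces a solution of \eqref{LTD}, contrary to the choice of $F$.

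So eigenvalues exist arbitrarily close to $\ell_0$. Proposition \ref{propres}(1) allows the normalization.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Write $\ell_\ep=\sigma+i\sigma'$, $\xi=\ep Kx+\ep^2\sigma't$ and $a=a_0e^{\ep^2\sigma t}$. We look for
\begin{equation}\label{series}
\Xi=\ep\sum_{n\ge1}a^n\Xi_n,\qquad\Xi_n=\sum_{|j|\le n}\Xi_{n,j}(Y)e^{ij\xi},\qquad\Xi_1=\Re(\Xi_*e^{i\xi}).
\end{equation}
Expand $\CN(\Xi)=\ep\sum_{n\ge2}a^n\CN_n$. The coefficient $\CN_n$ depends only on $\Xi_1,\dots,\Xi_{n-1}$. We must solve \eqref{res} for $\Xi_{n,j}$, with source $\CN_{n,j}$ and
\[
\al=j\ep K,\qquad\la=\ep^2(n\sigma+ij\sigma').
\]
Only finitely many $n$ give $|\ell|<N$. So by \eqref{nonres}, Lemma \ref{lemeig} and compactness in $(M,K)$, all these pairs with $n\ge2$ are regular for one fixed $d_0$, provided $\ep\le\ep_0$. This defines the $\Xi_n$. They are real for real $Y$, by uniqueness.

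We extend the norms to trigonometric polynomials by summing over $j$. Let $\langle\Xi_n\rangle_\theta$ be the left side of \eqref{hol} for $\Xi_n$. We claim that
\begin{equation}\label{ind}
\langle\Xi_n\rangle_\theta\le C_*Q^{n-1}n^{-3}(\theta_0-\theta)^{1-n}\qquad(\theta_0/2\le\theta<\theta_0),
\end{equation}
with $C_*,Q$ independent of $\ep,M,K$. For $n=1$ this follows from Corollary \ref{corhol}, which fixes $C_*\ge1$.

Assume \eqref{ind} at the orders $l<n$. Note that $\Omega_{n,\theta}\subset\Omega_{l,\theta}$, and that these sets are star-shaped about $0$. Hence
\[
|D_0\Xi_l|+|\pa_x\Xi_l|+|v_l/Y|\lesssim l\ep\langle\Xi_l\rangle_\theta ,
\]
where $D_0$ includes the derivative of $a^l$. The first two bounds hold with the weight as well. If $Y\in\Omega_{l,\theta}$ and $|\zeta|<\theta'-\theta$, then $e^\zeta Y\in\Omega_{l,\theta'}$. Cauchy's inequality in $\zeta$, with $\theta'=\theta+(\theta_0-\theta)/(l+1)$, gives
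\[
\|Y\pa_Y\Xi_l\|_{l,\theta}\lesssim C_*Q^{l-1}l^{-2}(\theta_0-\theta)^{-l}.
\]
We use the inequalities $\sum_{0<l<n}l^{-\gamma}(n-l)^{-\gamma}\lesssim n^{-\gamma}$ for $\gamma=2,3$. They show that the coefficient of $\ep a^l$ in each expression \eqref{quad}, for $l\le n$, has norm
\[
O\big(\ep^2C_*^2Q^{l-2}l^{-2}(\theta_0-\theta)^{1-l}\big).
\]
If $\Phi$ is one of the analytic functions, the coefficient of $a^l$ in $\Phi(Mq)-\Phi(0)$, for $l<n$, has norm at most
\[
C\sum_{i\ge1}(C\ep C_*/Q)^i\,Q^ll^{-3}(\theta_0-\theta)^{-l}\lesssim Q^ll^{-3}(\theta_0-\theta)^{-l},
\]
when $Q/C_*$ is large. Therefore
\[
\|\CN_n\|_{n,\theta}\lesssim\ep^2C_*^2Q^{n-2}n^{-2}(\theta_0-\theta)^{1-n}.
\]
Corollary \ref{corhol} gains the factor $(n\ep^2)^{-1}$. This proves \eqref{ind} for $Q/C_*$ large.

Take $\theta=\theta_0/2$. By \eqref{ind} and Proposition \ref{propres}, there is a uniform $Q_1$ such that
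\begin{equation}\label{geom}
\langle\Xi_n\rangle_{\theta_0/2}+\sum_j\CE(\Xi_{n,j})\le Q_1^n .
\end{equation}
By Cauchy's inequality, on the real ray each derivative of $\Xi_n$ costs at most a fixed power of $Cn/(M\ep)$, and the weight is preserved. So for $a_0Q_1\ll1$, the series \eqref{series} converges with all derivatives up to the wall. Its sum solves \eqref{NS} and satisfies \eqref{t1}. It also satisfies the upper bound in \eqref{t2}.

Next, $\ep|m(0)|\lesssim n$ for the frequencies of order $n$. So \eqref{geom} gives $\ep|\pa_Yu_n(0)|\lesssim nQ_1^n$. With $\ep u_*'(0)=1$, this proves \eqref{t3} for small $a_0$. By Lemma \ref{lemlim} we have $\|u_*\|\gtrsim1$, which gives the lower bound in \eqref{t2}.

Finally, in the original variables the terms of order $n$ have frequencies at most $nK\ep^{-3}$ and carry the factor $e^{n\sigma t/\ep^2}$. Since $(nK\ep^{-3})^\varsigma=o(n\ep^{-2})$ for $\varsigma<2/3$, Remark \ref{rem}(b) follows. \qed

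\subsection{Proof of Theorem \ref{thm2}}
We first check \eqref{far}. In this paragraph constants may depend on $n$. For $j\ne0$, Lemma \ref{lemlim} gives $|v_{n,j}|+|q_{n,j}|\lesssim\ep$ in a sector. Hence $|v_{n,j}'|\lesssim\ep/r$ on the real ray. The relation $i\al u=d-v'$ then yields $|\Xi_{n,j}|\lesssim\ep+1/r$. For $j=0$ we have $v'=d=O(\ep^2)$. Thus for $r\ge1$,
\[
|D_0\Xi_n|+|\pa_x\Xi_n|+|v_n/Y|\lesssim\ep(\ep+1/r).
\]
By \eqref{quad}, $|\CN_n|\lesssim\ep^2(\ep+1/r)$, and \eqref{far} holds.

We now show by induction on $n$ that the rescaled coefficients converge. For $n=1$ this follows from Lemmas \ref{lemlim} and \ref{lemTD}. Suppose it is true at the orders below $n$, with limits $(u_l,V_l)$. For bounded $z$ we have $D_0\Xi_l=O(\ep^2)$ and $v_l=O(\ep^2)$. So the first component of $\ep^{-2}\CN_n(\ep z)$ converges to
\[
F_n=-\sum_{0<l<n}\big(u_l\pa_Xu_{n-l}+V_l\pa_zu_{n-l}\big).
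\]
For $j\ne0$, Lemma \ref{lemlim} shows that every limit point solves \eqref{LTD} with source $F_{n,j}$. By \eqref{nonres} there is only one such solution. For $j=0$ we have $v_{n,0}(\ep z)/\ep^2\to0$. Then $u_{n,0}(\ep z)$ converges in $C^1_{\rm loc}$ to the unique bounded solution of $n(\Re\ell_0)u-u''=F_{n,0}$ with $u(0)=0$. This completes the induction.

For bounded $z$, \eqref{geom} bounds the order $n$ terms of the four quantities in Theorem \ref{thm2} by $Cn^2Q_1^na^n$. We may therefore sum the limits. The result solves the differential equations and the wall conditions in \eqref{TD}.

The limits $\omega_n=\pa_zu_n$ satisfy, mode by mode,
\[
(\ell+ikz)\omega_n-\omega_n''=-\sum_{0<l<n}\big(u_l\pa_X\omega_{n-l}+V_l\pa_z\omega_{n-l}\big),
\]
and they grow at most polynomially. By induction and variation of constants, they decay faster than any power of $z$, together with their derivatives. So $u_n$ has a limit $A_n$ as $z\to\infty$, and $P_n=\beta^{-1}|\pa_X|A_n$ by \eqref{LTD}. The series for $\mathcal U-z$ converges uniformly in $z$, which gives the remaining conditions in \eqref{TD}. The last assertions of the theorem follow from \eqref{t2} and \eqref{t3}. \qed

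\subsection{Proof of Theorem \ref{thm3}}
We use the construction above with $M_0=1/2$ and $K_1=2K_0$. Choose an integer $k_2>0$ such that $\vec k=(k,k_2)$ satisfies
\[
1\le\frac{|\vec k|}{K_0^{4/3}k^{-1/3}\nu^{-1/2}}\le2^{4/3}.
\]
If $k\le c\nu^{-3/8}$ with $c$ small, this is possible, and $|\vec k|\ge2(1+M)k$. Write $\vec k=|\vec k|(\cos\gamma,\sin\gamma)$, and define
\[
\ep^4=\sqrt\nu/\cos\gamma,\qquad K=k\ep^3,\qquad\tilde M=M\cos\gamma .
\]
Then $K\in[K_0,2K_0]$, $\tilde M\le1/2$ and $\sqrt\nu|\vec k|=\ep K$. Also $\ep\approx k^{-1/3}$, so $\ep\le\ep_0$ for $k\ge k_*$.

Let $\vec e=(\cos\gamma,\sin\gamma)$ and $\vec e^\perp=(\sin\gamma,-\cos\gamma)$ be horizontal unit vectors, and let $\vec e_y$ be the normal one. We seek
\[
\vec u=\cos\gamma\,\big[(U+u)\vec e+v\vec e_y\big]+\sin\gamma\,(U+w)\vec e^\perp .
\]
The functions $u,v,w,\rho$ depend only on the rescaled variables $\big(t\cos\gamma,\ \vec e\cdot(x_1,x_2),\ y\big)/\sqrt\nu$. For $(u,v,\rho)$, the system \eqref{NS} is exactly the planar system, with viscosity $\mu=\ep^4$ and Mach number $\tilde M$. We take the solution \eqref{series}. The remaining component must solve
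\[
(D_0-\mu\Delta)w+U'v+\mu\tilde MU''q=\CN_w,\qquad w|_{Y=0}=0 .
\]
Here $\CN_w$ is the first component of \eqref{N}, with $w$ in place of the differentiated $u$.

We add $w$ to $\Xi$ as a fourth component. The bound on $v'$ in \eqref{hol} gives $|U'v|\lesssim|s|\CE_*$, also with the weight. So Lemma \ref{lemairy} yields $\|w\|+\|w'/m\|\lesssim\CE_*$ on each ray, where $\CE_*$ now includes the source of $w$. This holds at the order $n=1$ too. The weight and the disk are handled as in Corollary \ref{corhol}. The new nonlinear terms have the form \eqref{quad}. Therefore \eqref{ind} and \eqref{geom} hold for the enlarged series, with larger constants.

The first coefficient satisfies $\|w_*\|\gtrsim1$ for small $\ep$. Otherwise, passing to the limit in its equation in the variable $z$ would give $V=0$, contrary to $\ep u_*'(0)=1$. Hence, for small $a_0$, we have $\|\vec u-\vec u_s\|_{L^\infty}\gtrsim\ep a_0$ at $t=0$, because $\sin\gamma\ge1/2$.

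In the original time the growth rate is
\[
\ep^2\sigma\cos\gamma/\sqrt\nu=\sigma\ep^{-2}\approx k^{2/3}.
\]
The solution is a function of $\vec k\cdot(x_1,x_2)$ with period $2\pi$, so it is defined on $\mathbb T^2$. Since $\tilde M\ge M\sqrt\nu$, the $H^j$ bounds follow as before. For the last assertion, take $k=k_*$ and start at time $-C_{j,N}|\log\nu|$. \qed

\section{Appendix}
Throughout, $\al\ge0$ and \eqref{Sigma} holds. In particular $|\arg\la|\le\pi/2-\eta$ for a fixed $\eta>0$.

\begin{lemma}\label{lemsym}
For small $\theta_0$, we have $|s|\approx|\la|+\al\min(r,1)$ and $|\Gamma|\approx1+\mu M^2|s|$. The numbers $m^2$ and $\ka^2$ have arguments bounded away from $\pm\pi$, and
\[
|m|^2\approx\al^2+|s|/\mu,\qquad|\ka|^2\approx\al^2+M^2|s|^2/|\Gamma| .
\]
The same holds with $s$ replaced by $\la$, or with $\Gamma$ replaced by $1$.
\end{lemma}
\begin{proof}
We have $|U(re^{i\theta})-U(r)|\lesssim\theta_0\min(r,1)$ and $U(r)\approx\min(r,1)$. Thus $|U|\le1+C\theta_0$, $|\arg U|\le C\theta_0$, and $\arg s\in[-\pi/2+\eta,\pi/2+C\theta_0]$. This gives the claims for $s$, $\Gamma$ and $m$.

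Write $\ka^2=\al^2+\Theta$ with $\Theta=M^2s^2/\Gamma$. Fix $\iota>0$ with $M_0(1+\iota)<1$. If $|\la|\le\iota\al$, then for small $\theta_0$
\[
|\Theta|\le\frac{M_0^2(1+\iota+C\theta_0)^2}{\cos(C\theta_0)}\,\al^2\le(1-c')\al^2 .
\]
If $|\la|\ge\iota\al$, then $\Re s\gtrsim|s|$ for small $\theta_0$. Since $\arg\Gamma$ lies between $0$ and $\arg s$, we get $|\arg\Theta|\le2|\arg s|\le\pi-c'$. Either bound implies the claims for $\ka$. The two variants have the same proof.
\end{proof}

\begin{lemma}\label{lemscal}
Let $\mathfrak m$ be bounded above and below on a ray, with $\Re(e^{i\theta}\mathfrak m)\gtrsim|\mathfrak m|$ and $|\mathfrak m'|\le\eta_0|\mathfrak m|^2$, where $\eta_0$ is small. Let $y$ and $y'-h_2$ be bounded, and suppose that
\[
(y'-h_2)'-\mathfrak m^2y=h_1 .
\]
Then for $j=0,1$,
\[
\big\||\mathfrak m|^{-j}(|\mathfrak my|+|y'-h_2|)\big\|\lesssim\big\||\mathfrak m|^{-j}(|h_1/\mathfrak m|+|h_2|)\big\|+|\mathfrak m|^{-j}\min\big(|\mathfrak my|,|y'-h_2|\big)\Big|_{Y=0}.
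\]
\end{lemma}
\begin{proof}
The functions $y_\pm=y'-h_2\pm\mathfrak my$ solve
\[
y_\pm'=\pm\mathfrak my_\pm+h_1\pm\mathfrak mh_2\pm\mathfrak m'y .
\]
Integrate $y_+$ from infinity and $y_-$ from $0$, using $|y_-(0)|\le|y_+(0)|+2\min(|\mathfrak my|,|y'-h_2|)(0)$. The kernels are bounded by $\exp(-c'\int|\mathfrak m|dr)$, while $|\mathfrak m|$ changes by a factor at most $\exp(\eta_0\int|\mathfrak m|dr)$. The term $\mathfrak m'y$ contributes $O(\eta_0)$ times the left side, and is absorbed.
\end{proof}

\begin{lemma}\label{lemairy}
For small $\ep$, the problem $(s-\mu\Delta_\al)y=h$, $y(0)=0$, with $h$ bounded and continuous, has a unique bounded solution, and
\[
\|y\|+\|y'/m\|\lesssim\|h/(\mu m^2)\| .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{lemode} it suffices to prove the estimate. We have $|m'|/|m|^2\lesssim\al\sqrt\mu\,|s|^{-3/2}$. This is $O(|\ell|^{-1/2})$, so Lemma \ref{lemscal} applies if $|\ell|$ is large.

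If $\ell$, and hence $k$, is bounded, the same quantity is $O(1/R)$ for $r\ge\ep R$. Lemma \ref{lemscal} then applies on that part of the ray. So if the estimate failed along a sequence with $\ep\to0$, the normalized functions $y(\ep z)$ would converge to a nonzero bounded solution of
\[
y''=(\ell+ikz)y,\qquad y(0)=0 .
\]
This is impossible. For $k=0$ it is clear, and for $k>0$ it follows from $\Ai(z_0)\ne0$.
\end{proof}

\begin{lemma}\label{lemode}
Let the matrix $\mathbb A(Y)$ be holomorphic in a sector and converge there to $\mathbb A_\infty$ as $|Y|\to\infty$. Suppose that $e^{i\theta}\mathbb A_\infty$ has no purely imaginary eigenvalue for any direction $\theta$ of the sector. Consider $y'=\mathbb Ay+h$.

(1) On each ray, the homogeneous solutions that are bounded at infinity decay exponentially. They form a space of the same dimension as the stable space of $e^{i\theta}\mathbb A_\infty$. If $h$ is bounded, or $O(1/r)$, there is a solution with the same behavior at infinity.

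(2) This space of homogeneous solutions does not depend on the ray.

(3) Suppose also that $\mathbb A$ and $h$ are holomorphic near $0$, and that $h$ is bounded and holomorphic in the sector. If a fixed linear condition at $0$ determines a unique bounded solution on each ray, then these solutions are restrictions of one holomorphic function.
\end{lemma}
\begin{proof}
Part (1) is the standard roughness of exponential dichotomies \cite{C}. It is proved by a contraction for large $r$, which preserves holomorphic dependence on parameters.

For (2) and (3), substitute $Y=e^\zeta r$ with $\zeta$ complex. By Cauchy's inequality, the coefficients and the source of the resulting system in $r$ are holomorphic in $\zeta$ for the supremum norm, on $r\ge1$ in case (2) and on $r\ge0$ in case (3). Therefore the decaying subspace in (2), viewed in the space of solutions on the sector, is holomorphic in $\zeta$. So is the value $y(0)$ in (3). Both are unchanged by real translations of $\zeta$, and hence constant.
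\end{proof}

\end{document}
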